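\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\D}{{\mathbb{D}}}
\newcommand{\B}{{\mathbb{B}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\T}{{\mathcal{T}}}
\newcommand{\G}{{\mathcal{G}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Green functions with many poles]{Pluricomplex Green functions with many poles: energy, capacity and mean field limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
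Let $\Om$ be a bounded hyperconvex domain in $\C^n$. To $N$ points of $\Om$ we attach an energy, built from values of multipole pluricomplex Green functions. After division by $N^{1+1/n}$, it $\Gamma$-converges to the pluricomplex energy. When the energies converge to that of the limit measure, the normalized Green functions converge to the solution of the Monge-Amp\`ere equation.

This gives a Fekete-Szeg\H o theorem for the Bedford-Taylor capacity of an arbitrary compact set. It also gives a greedy choice of poles in the set whose Green functions approximate the relative extremal function, with a rate for H\"older regular sets.

The associated Gibbs measures obey a large deviation principle at every inverse temperature $\beta>-2(n+1)$, and concentrate on solutions of the Monge-Amp\`ere mean field equation. Below this value, colliding poles make the partition function infinite.
\end{abstract}

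\maketitle
\tableofcontents

\section{Introduction}

\subsection{Definitions}

We study pluricomplex Green functions with simple logarithmic poles when the number of poles tends to infinity. For a fixed number of colliding poles, Magn\'usson, Rashkovskii, Sigurdsson and Thomas \cite{MRST} found that the limit depends on how the poles come together. A similar thing happens with many poles: their limit distribution does not determine the limit of the Green functions. We introduce a single number, the energy of the set of poles, which controls this phenomenon. With it, the discrete potential theory of plane domains can be carried over to the complex Monge-Amp\`ere operator.

Throughout, $n\ge2$ and $\Om\subset\C^n$ is a bounded hyperconvex domain of diameter $d$. We normalize $d^c$ so that $(dd^c\log|z|)^n=\delta_0$. For a set $S\subset\Om$ of $N$ points, let
$$
G_S:=\sup\{u\in PSH_-(\Om): u(z)\le\log|z-p|+O(1)\text{ near each }p\in S\},
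$$
$$
g_S:=N^{-1/n}G_S,\qquad L_S:=\frac1N\sum_{p\in S}\delta_p ,
$$
so that $(dd^cg_S)^n=L_S$. We put $G_\emptyset=0$. Convergence of measures means weak convergence on $\overline\Om$.

For a compact set $K\subset\Om$, the \emph{relative extremal function} $h_K$ is the upper regularization of $\sup\{u\in PSH_-(\Om):u\le-1\text{ on }K\}$. The \emph{Bedford-Taylor capacity} is $\Capa(K)=\int(dd^ch_K)^n$.

Let $\T$ be the class of plurisubharmonic functions which are continuous on $\overline\Om$, vanish on $\partial\Om$, and have finite Monge-Amp\`ere mass. The \emph{pluricomplex energies} of $u\in\T$ and of a finite positive measure $\mu$ are
$$
I(u):=\int(-u)(dd^cu)^n,\qquad
E(\mu):=\sup_{u\in\T}\Big(\int(-u)\,d\mu-\frac{I(u)}{n+1}\Big).
$$
If $\mu$ is carried by $\Om$ and $E(\mu)<\infty$, we write $u_\mu$ for Cegrell's finite energy solution of $(dd^cu)^n=\mu$; see Section \ref{prelim}.

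\subsection{The energy of a finite set}

\begin{defn}
\label{defen}
For $a=(a_1,\dots,a_N)\in\Om^N$, let $S_j:=\{a_1,\dots,a_j\}$ and
$$
H(a):=-\sum_{j=1}^{N-1}G_{S_j}(a_{j+1})\in[0,\infty].
$$
The \emph{energy} $W(a)$ is the average of $H$ over the $N!$ reorderings of $a$.
\end{defn}

Both numbers are finite exactly when the points are distinct. In that case we write $g_a$, $L_a$ for $g_{S_N}$, $L_{S_N}$, and $W(S_N)$ for $W(a)$.

In one variable, $H$ and $W$ both reduce to the Green energy $-\sum_{i<j}G_{\{a_i\}}(a_j)$. In several variables they are not sums over pairs. The following inequality takes the place of the positivity of the Green kernel, and all our results depend on it.

\begin{prop}
\label{key}
Let $u\in\T$, $a\in\Om^N$, and let $r>0$ be such that $B(a_j,r)\subset\Om$ for all $j$. Then
$$
H(a)\ge-\sum_{j=1}^N\sup_{B(a_j,r)}u-\frac{I(u)}{n+1}-\frac{n}{n+1}\,N\log\frac dr .
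$$
\end{prop}

The proof is in Section \ref{gineq}, after Lemma \ref{upper}.

\subsection{Main results}

The first two parts of the next theorem say that the normalized energy $\Gamma$-converges to $E$. The third is a criterion for the convergence of Green functions.

\begin{theorem}
\label{thmlim}
Let $\mu$ be a probability measure on $\Om$.
\begin{enumerate}
\item If $a^N\in\Om^N$ and $L_{a^N}\to\mu$, then $\liminf N^{-1-1/n}W(a^N)\ge E(\mu)$.
\item If $E(\mu)<\infty$, there are $a^N\in\Om^N$, with all points in the support of $\mu$, such that
\begin{equation}
\label{recov}
L_{a^N}\to\mu,\qquad N^{-1-1/n}W(a^N)\to E(\mu).
\end{equation}
\item If $E(\mu)<\infty$ and \eqref{recov} holds, then $g_{a^N}\to u_\mu$ in $L^1(\Om)$.
\end{enumerate}
The same is true with $H$ in place of $W$. In (1) and (3), $N$ may run through any infinite set of integers.
\end{theorem}

Minimizing the energy over a compact set recovers its capacity. No regularity of the set is needed.

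\begin{theorem}
\label{thmfek}
For every compact set $K\subset\Om$,
$$
\lim_{N\to\infty}N^{-1-1/n}\inf_{K^N}W=\frac n{n+1}\Capa(K)^{-1/n}.
$$
Suppose that $\Capa(K)>0$, and that $a^N\in K^N$ satisfy $W(a^N)=\inf_{K^N}W+o(N^{1+1/n})$. Then
$$
L_{a^N}\to\mu_K:=\frac{(dd^ch_K)^n}{\Capa(K)},\qquad \Capa(K)^{1/n}g_{a^N}\to h_K\ \text{ in }L^1(\Om).
$$
\end{theorem}

For any set $S$ of $N$ points, a comparison of masses gives
\begin{equation}
\label{cheb}
-\max_KG_S\le\big(N/\Capa(K)\big)^{1/n}.
\end{equation}
This bound is attained asymptotically if each new pole is simply put where the current Green function is largest.

\begin{theorem}
\label{thmgreedy}
Let $K\subset\Om$ be compact, with $c:=\Capa(K)>0$. Take any $a_1\in K$, and choose $a_{N+1}\in K$ inductively so that
$$
G_{S_N}(a_{N+1})=\max_KG_{S_N}=:-M_N .
$$
\begin{enumerate}
\item We have $G_{S_N}\le M_Nh_K$ on $\Om$, and
$$
\frac N{M_N^n}\to c,\qquad L_{S_N}\to\mu_K,\qquad \frac{G_{S_N}}{M_N}\to h_K\ \text{ in }L^1(\Om).
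$$
\item Suppose that $h_K\le-1+A\dist(\cdot,K)^\tau$ for some $A,\tau>0$. Then the numbers $\Delta_j:=(j/c)^{1/n}-M_j\ge0$ satisfy
$$
\frac1N\sum_{j<N}\Delta_j\le\frac{\log N}{(n+1)\tau}+O(1),\qquad \Delta_N=O\big(N^{1/(2n)}\sqrt{\log N}\big).
$$
\end{enumerate}
\end{theorem}

These three theorems are proved in Section \ref{secconv}.

\smallskip
{\bf Remark.} The hypothesis of (2) holds with $\tau=1$ for unions of closed balls of a fixed radius, and with $\tau=1/2$ for cubes in $\R^n$. Under it, for at least half of the $j$ in $[N/2,N)$, the function $G_{S_j}/M_j$ lies below $h_K$ and has total mass $c+O(N^{-1/n}\log N)$. The theorem is also a Schwarz lemma: a holomorphic function bounded by $1$ on $\Om$ and vanishing to order $m$ on $S_N$ is bounded by $e^{-mM_N}$ on $K$.

\smallskip
Next we let the poles be random. Let $\nu$ be the normalized Lebesgue measure on $\Om$. For $\beta\in\R$, define a probability measure on $\Om^N$ by
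$$
P_{N,\beta}:=\frac1{Z_{N,\beta}}\,e^{-\beta N^{-1/n}W}\nu^{N},\qquad Z_{N,\beta}:=\int_{\Om^N}e^{-\beta N^{-1/n}W}d\nu^{N},
$$
provided the integral is finite. For $n=1$ this would be the point vortex ensemble.

For a probability measure $\mu$ on $\overline\Om$, let $\Ent(\mu)$ be its entropy relative to $\nu$. We shall see that $E(\mu)$ is finite when $\Ent(\mu)$ is. We put $F_\beta(\mu):=\beta E(\mu)+\Ent(\mu)$ in that case, and $F_\beta(\mu):=+\infty$ otherwise.

\begin{theorem}
\label{thmgibbs}
Let $\beta>-2(n+1)$. Then $Z_{N,\beta}<\infty$ for large $N$, the functional $F_\beta$ is lower semicontinuous, and the following hold.
\begin{enumerate}
\item $-N^{-1}\log Z_{N,\beta}\to\min F_\beta$. Under $P_{N,\beta}$, the measures $L_a$ satisfy a large deviation principle with speed $N$ and rate function $F_\beta-\min F_\beta$.
\item If $\mu$ minimizes $F_\beta$, then $u=u_\mu$ solves
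\begin{equation}
\label{mfe}
(dd^cu)^n=\frac{e^{\beta u}\,\nu}{\int e^{\beta u}d\nu}.
\end{equation}
The minimizer is unique when $\beta\ge0$.
\item For each $\eps>0$, outside an event whose $P_{N,\beta}$-probability is exponentially small in $N$, we have $\|g_a-u_\mu\|_{L^1}<\eps$ for some minimizer $\mu$.
\end{enumerate}
\end{theorem}

Section \ref{secrandom} is devoted to the proof. Note that \eqref{mfe} makes $dd^cu$ a K\"ahler-Einstein metric wherever $u$ is smooth, with Einstein constant of the sign of $-\beta$.

\subsection{Examples}

The energy hypothesis in Theorem \ref{thmlim} (3) cannot be dropped, and the constant $2(n+1)$ in Theorem \ref{thmgibbs} cannot be increased.

\begin{prop}
\label{examples}
\begin{enumerate}
\item[(i)] In the bidisk, there are sequences of finite sets $S$ whose counting measures $L_S$ have the same limit, of finite energy, while the limits of $g_S$ form a continuum.
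\item[(ii)] If $\beta<-2(n+1)$, then $Z_{N,\beta}=\infty$ for all large $N$.
\end{enumerate}
\end{prop}

Both parts are checked in Section \ref{ex}. The divergence in (ii) comes from the situation of \cite{MRST}, where all the poles tend to one point.

\subsection{Open questions}

In Theorem \ref{thmgreedy} the upper bound is pointwise, but convergence is obtained only in $L^1$. If $K$ is regular and holomorphically convex, do the greedy Green functions converge locally uniformly on $\Om\setminus K$? Under the hypothesis of part (2), is $\Delta_N=O(\log N)$ for every $N$? We also leave open the critical case $\beta=-2(n+1)$.

\subsection{Earlier work \& origins of the question}

For a fixed number of poles, the study begun in \cite{MRST} was continued in \cite{RT} and \cite{DT}.

Zakharyuta conjectured that $h_K$ can be approximated by multipole Green functions, in connection with Kolmogorov's problem on widths; see \cite{BN} for the history. Nivoche \cite{Ni} and Poletsky \cite{Po} proved the conjecture for regular compact sets. They obtain uniform convergence away from the set, which we do not. Their poles are weighted and come from auxiliary analytic polyhedra. The new points here are that the poles are chosen in $K$ by an explicit rule, that $K$ is arbitrary, and that there is a rate. We do not use their theorems.

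In one variable, Theorem \ref{thmfek} is Tsuji's hyperbolic version \cite{Ts} of the Fekete-Szeg\H o theorem, and the greedy rule is Leja's \cite{Lej}. For polynomials and line bundles, where the energy is the logarithm of a determinant, the equidistribution of Fekete points is due to Berman, Boucksom and Witt Nystr\"om \cite{BBW}. The variational use of $E$ comes from \cite{BBGZ} and \cite{ACC}. A tropical many-point limit leading to the real Monge-Amp\`ere equation is studied in \cite{KLSS}.

The mean field limit of point vortices in the plane is due to Caglioti, Lions, Marchioro and Pulvirenti \cite{CLMP} and to Kiessling \cite{Ki}. Our use of exchangeability follows theirs. Berman \cite{Be} proved a large deviation principle at positive temperature for determinantal energies on compact manifolds, and conjectured one at negative temperature on Fano manifolds (see \cite{XZ}). His program is the model for Theorem \ref{thmgibbs}, though our point process is a different one. Berman and Berndtsson \cite{BB} solved \eqref{mfe} by a variational method in the range which, in our normalization, is $-2(n+1)<\beta<0$. Lemma \ref{mt} below is a counterpart of their Moser-Trudinger inequality for Green functions, whose energy $I$ is infinite.

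\section{Energy and capacity}
\label{prelim}

We collect the known facts that we use. For the comparison principle and the basic properties of $h_K$ and $\Capa$, see \cite{BT} and \cite{Kl}. As in \cite{Ce1}, $\mathcal E_0$ is the class of bounded plurisubharmonic functions with boundary limit $0$ and finite Monge-Amp\`ere mass.

\smallskip
{\bf (A)} \cite{De}, \cite{Lel}. The function $G_S:\overline\Om\to[-\infty,0]$ is continuous, is finite off $S$, vanishes on $\partial\Om$, and depends continuously on the poles while they are distinct. Moreover
$$
G_S+G_{S'}\le G_{S\cup S'}\le G_S,\qquad G_S(z)\ge\sum_{p\in S}\log\frac{|z-p|}d .
$$
So deleting entries of $a$ does not increase $H(a)$, and $W(S')\le W(S)$ when $S'\subset S$.

\smallskip
{\bf (B)} \cite{Ce1}, \cite{Ce2}. Every $u\in PSH_-(\Om)$ is a decreasing limit of functions in $\T$. Put $I(u):=\sup\{I(w):w\in\T,\ w\ge u\}$. The condition $I(u)<\infty$ defines Cegrell's class $\mathcal E_1\supset\mathcal E_0$, on which $I(u)=\int(-u)(dd^cu)^n$.

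\smallskip
{\bf (C)} \cite{Ce2}. For $u,v\in\mathcal E_0$, integration by parts gives
$$
I(u)-I(v)=\sum_{k=0}^n\int(v-u)(dd^cu)^k\wedge(dd^cv)^{n-k},
$$
and shows that the terms increase with $k$. So when $u\le v$,
\begin{equation}
\label{incr}
\int(v-u)(dd^cu)^n\le I(u)-I(v)\le(n+1)\int(v-u)(dd^cu)^n .
\end{equation}
It also shows that if $v,w\in\mathcal E_0$ and $v\ge G_S$, then
\begin{equation}
\label{mono}
\int(-w)(dd^cv)^n\le-\sum_{p\in S}w(p),\qquad \int(dd^cv)^n\le\#S .
\end{equation}

\smallskip
{\bf (D)} \cite{Ce1}, \cite{ACC}. A finite measure $\mu$ on $\Om$ has $E(\mu)<\infty$ if and only if $\mu=(dd^cu_\mu)^n$ for some $u_\mu\in\mathcal E_1$. In that case $\mu$ does not charge pluripolar sets, and $u_\mu$ is the only maximizer in $\mathcal E_1$ of $\int(-u)d\mu-I(u)/(n+1)$. The maximum is $E(\mu)=\frac n{n+1}I(u_\mu)$. By scaling, $E(t\mu)=t^{1+1/n}E(\mu)$.

\smallskip
{\bf (E)} \cite{BT}, \cite{Kl}. For compact $K$, we have $h_K\in\mathcal E_0$, the measure $(dd^ch_K)^n$ is carried by $K$, and $h_K=-1$ on $K$ outside a pluripolar set. Thus $I(h_K)=\Capa(K)$. If $h_K=-1$ on all of $K$, as for a finite union of closed balls, then $h_K\in\T$. For a Borel set $X$, $\Capa(X)$ is the supremum of $\int_X(dd^cu)^n$ over plurisubharmonic $u$ with $-1\le u\le0$.

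\smallskip
{\bf (F)} \cite[Proposition 6.1]{ACKPZ}. For each $b<2n$ there is $C$ such that every Borel set $X\subset\Om$ has volume at most $C\exp(-b\Capa(X)^{-1/n})$.

\smallskip
If $G_S\le-t$ on $K$, then $G_S\le th_K$, and \eqref{mono} gives \eqref{cheb}. In particular
\begin{equation}
\label{sublevel}
\Capa(\{g_S\le-t\})\le t^{-n},\qquad t>0 .
\end{equation}
By (F), the functions $g_S$ are bounded in $L^2(\Om)$. Being plurisubharmonic, they form a relatively compact subset of $L^1(\Om)$. We denote its closure by $\G\subset PSH_-(\Om)$.

\section{General inequalities}
\label{gineq}

\subsection{The capacity of small balls}

Let $u$, $a$, $r$ be as in Proposition \ref{key}. We may assume that the $a_j$ are distinct. For large $T$, put
$$
\rho:=de^{-T},\quad B_j:=\overline B(a_j,\rho),\quad K_j:=B_1\cup\dots\cup B_j,\quad w_j:=Th_{K_j},\quad w_0:=0 .
$$
We estimate $I(w_N)=T^{n+1}\Capa(K_N)$ from both sides, up to $o(1)$, as $T\to\infty$ with the points fixed.

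\begin{lemma}
\label{lower}
$I(w_N)\ge NT-(n+1)H(a)-o(1)$.
\end{lemma}

\begin{proof}
Fix $j$ and write $G:=G_{S_{j-1}}$. Fix a closed ball $\overline B(a_j,s)\subset\Om$ containing no other $a_i$, and let $\omega$ be the oscillation of $G$ on it.

We have $G\le-T+O(1)$ on $K_{j-1}$. So there is $\theta=1+O(1/T)$ with $\theta G\le-T$ on $K_{j-1}$, whence $\theta G\le w_{j-1}$. Put $\lambda:=1+T^{-1}\theta\max_{B_j}G$, which is positive for large $T$. The function
$$
\theta G(z)+\lambda\log\frac{|z-a_j|}d
$$
is negative, plurisubharmonic, and at most $-T$ on $K_j$. It is therefore a minorant of $w_j$. On the sphere $|z-a_j|=s$ this gives $w_j\ge-T+\kappa\log(s/\rho)$, where
$$
\kappa:=\lambda-\frac{\theta\omega}{\log(s/\rho)}=1+\frac{G(a_j)-\omega}T+o\Big(\frac1T\Big).
$$

Let $0<\kappa'<\kappa$. For small $\eta>0$, the function
$$
\psi(z):=-T+\eta+\kappa'\log^+\frac{|z-a_j|}\rho
$$
is less than $w_j$ on that sphere and greater than $w_j$ on $B_j$. By the comparison principle, the mass of $(dd^cw_j)^n$ in $B(a_j,s)$ is at least $\kappa'^n$. For large $T$ all this mass lies on $B_j$. Hence $\int_{B_j}(dd^cw_j)^n\ge\kappa^n$.

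Since $w_j\le w_{j-1}$, the first inequality in \eqref{incr} now yields
$$
I(w_j)-I(w_{j-1})\ge\big(T+\theta\min_{B_j}G\big)\kappa^n=T+(n+1)G(a_j)-n\omega+o(1).
$$
We can make $\omega$ arbitrarily small by the choice of $s$. Summing over $j$ gives the result.
\end{proof}

\begin{lemma}
\label{upper}
Let $m_j:=\sup_{B(a_j,r)}u$ and $\ell:=\log(d/r)$. Then
$$
I(w_N)\le NT+I(u)+(n+1)\sum_{j}m_j+nN\ell+o(1).
$$
\end{lemma}

\begin{proof}
For $t\ge0$ let
$$
v_t:=\sup\{\varphi\in PSH(\Om):\ \varphi\le u\text{ on }\Om,\ \varphi\le-t\text{ on }K_N\}.
$$
This is the plurisubharmonic envelope of the continuous function $\min(u,th_{K_N})$. It lies between $u+th_{K_N}$ and $0$, so it belongs to $\mathcal E_0$. We have $v_0=u$ and $v_T\le w_N$, and $0\le v_s-v_t\le t-s$ for $s<t$.

By the usual balayage on small balls, $v_t$ is maximal on the open set $\{v_t<u\}\setminus K_N$. On $\{v_t=u\}$ we have $v_s=v_t$. So the second inequality in \eqref{incr} gives
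\begin{equation}
\label{step}
I(v_t)-I(v_s)\le(n+1)(t-s)\sum_j\int_{B_j}(dd^cv_t)^n .
\end{equation}

Let $M:=\max|u|$. On $B(a_j,r)$ we have $-\max(t,M)\le v_t\le m_j$. The capacity of $B_j$ relative to $B(a_j,r)$ is $(\log(r/\rho))^{-n}=(T-\ell)^{-n}$. Therefore
$$
\int_{B_j}(dd^cv_t)^n\le\frac{(\max(t,M)+m_j)^n}{(T-\ell)^n}.
$$
Sum \eqref{step} over a partition of $[0,T]$ and let its mesh tend to $0$. We obtain
$$
I(w_N)\le I(v_T)\le I(u)+\sum_j\frac{(T+m_j)^{n+1}+O(1)}{(T-\ell)^n}.
$$
The $j$-th term of the sum is $T+(n+1)m_j+n\ell+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Compare Lemmas \ref{lower} and \ref{upper}, cancel $NT$, and let $T\to\infty$.
\end{proof}

\begin{cor}
\label{corkey}
Let $u\in\T$ have modulus of continuity $\varpi$ on $\overline\Om$. For all $a\in\Om^N$ and $0<r<d$,
$$
H(a)\ge-\sum_ju(a_j)-\frac{I(u)}{n+1}-N\varpi(r)-N\log\frac dr .
$$
\end{cor}

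\begin{proof}
Delete the points with $\dist(a_j,\partial\Om)<r$. This does not increase $H$, and these points satisfy $-u(a_j)-\varpi(r)\le0$. Apply Proposition \ref{key} to the others.
\end{proof}

Take $u=N^{1/n}w$, where $w\in\T$ is fixed, and $r=d/N$. We get
\begin{equation}
\label{affine}
N^{-1-1/n}H(a)\ge\int(-w)\,dL_a-\frac{I(w)}{n+1}-o(1),
\end{equation}
uniformly in $a\in\Om^N$ as $N\to\infty$. By averaging, the same holds for $W$.

\subsection{An inequality for limit functions}

\begin{lemma}
\label{limit}
Suppose that along a sequence of finite sets $S$ we have $L_S\to\mu$, and $g_S\to u$ in $L^1(\Om)$. Then
$$
I(u)\le\int_\Om(-u)\,d\mu\le\frac{n+1}nE(\mu).
$$
\end{lemma}

\begin{proof}
Let $w\in\T$ with $w\ge u$. By Hartogs' lemma, the functions $v_S:=\max(g_S,w)\in\mathcal E_0$ tend to $w$ locally uniformly. Using \eqref{mono},
$$
I(w)\le\liminf\int(-w)(dd^cv_S)^n\le\lim\int(-w)\,dL_S=\int(-w)\,d\mu .
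$$
By the definition of $E(\mu)$, it follows that $\frac n{n+1}\int(-w)d\mu\le E(\mu)$. Now let $w$ decrease to $u$.
\end{proof}

\section{Convergence of energies and of Green functions}
\label{secconv}

\subsection{Proof of Theorem \ref{thmlim}}

Part (1), for both $H$ and $W$, follows from \eqref{affine}. Every tuple has a reordering for which $H\le W$. So it is enough to prove (2) for $W$ and (3) for $H$.

\begin{proof}[Proof of part (2)]
Suppose first that $\mu\le A\Capa$ for some constant $A$. We claim that
\begin{equation}
\label{usc}
g_S\to u\text{ in }L^1(\Om)\quad\Longrightarrow\quad\limsup\int(-g_S)\,d\mu\le\int(-u)\,d\mu .
\end{equation}
By \eqref{sublevel}, $\int(-g_S-t)_+d\mu\le At^{1-n}$ for $t>0$. Hence the integrals $\int(-g_S)d\mu$ are bounded, and it suffices to show that $\max(g_S,-t)\to\max(u,-t)$ weakly in $L^2(\mu)$.

Let $f$ be a weak limit point. By Mazur's lemma, there are convex combinations $\psi_k$ of the functions $\max(g_S,-t)$ which tend to $f$ $\mu$-almost everywhere and to $\max(u,-t)$ in $L^1(\Om)$. Since negligible sets are pluripolar \cite{BT}, $\limsup\psi_k=\max(u,-t)$ outside a pluripolar set. So $f=\max(u,-t)$ $\mu$-almost everywhere, and \eqref{usc} follows.

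Now let $a_1,a_2,\dots$ be independent with law $\mu$. Almost surely they are distinct and $L_{S_j}\to\mu$. The compactness of $\G$, \eqref{usc} and Lemma \ref{limit} then give
$$
\limsup_{j\to\infty}\int(-g_{S_j})\,d\mu\le\frac{n+1}nE(\mu).
$$
Let $Y_N:=N^{-1-1/n}W(S_N)$. By independence and symmetry,
$$
\EE\,Y_N=\frac1N\sum_{j=1}^{N-1}\Big(\frac jN\Big)^{1/n}\,\EE\int(-g_{S_j})\,d\mu .
$$
The integrals are bounded, so Fatou's lemma gives $\limsup\EE\,Y_N\le E(\mu)$. By part (1), $\liminf Y_N\ge E(\mu)$ almost surely. Hence $Y_N\to E(\mu)$ in probability, and we can select tuples satisfying \eqref{recov}.

In general, let $\mu_k$ be the normalized restriction of $\mu$ to $\{u_\mu>-k\}$. On this set $\mu$ coincides with $(dd^c\max(u_\mu,-k))^n\le k^n\Capa$, so the first case applies to $\mu_k$. We have $\mu_k\to\mu$ and $\mu_k\le(1+o(1))\mu$, whence $\limsup E(\mu_k)\le E(\mu)$. A diagonal choice, together with part (1), finishes the proof.
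\end{proof}

\begin{proof}[Proof of part (3)]
We may assume that $g_{a^N}\to u$ in $L^1(\Om)$, and must show that $u=u_\mu$. We test $u$ by adding a small proportion of new poles.

Let $\sigma$ be a probability measure on $\Om$ with bounded density, and let $\eps>0$. Let $b$ consist of $m=\lfloor\eps N\rfloor$ independent points with law $\sigma$. By (A),
$$
H(a^N,b)\le H(a^N)-N^{1/n}\sum_{i=1}^mg_{a^N}(b_i)+H(b).
$$
Since $\G$ is bounded in $L^1(\Om)$, we have $\EE\,H(b)\le C_\sigma m^{1+1/n}$.

Bound the left hand side from below by Corollary \ref{corkey}, applied to $N^{1/n}w$ with $w\in\T$ and $r=d/N$. Take expectations, divide by $N^{1+1/n}$, and let $N\to\infty$. The supremum over $w$ gives
\begin{equation}
\label{perturb}
E(\mu+\eps\sigma)\le E(\mu)+\eps\int(-u)\,d\sigma+C_\sigma\eps^{1+1/n}.
\end{equation}
On the other hand, testing with functions that decrease to $u_\mu$ gives
$$
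E(\mu+\eps\sigma)\ge E(\mu)+\eps\int(-u_\mu)\,d\sigma .
$$
Letting $\eps\to0$, we find $\int u\,d\sigma\le\int u_\mu d\sigma$ for every $\sigma$. Thus $u\le u_\mu$.

Together with Lemma \ref{limit}, this yields $I(u)\le\int(-u)d\mu=I(u_\mu)$. So $u\in\mathcal E_1$ and
$$
\int(-u)\,d\mu-\frac{I(u)}{n+1}\ge\frac n{n+1}I(u_\mu)=E(\mu).
$$
By the uniqueness in (D), $u=u_\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thmfek}}

Suppose that $c:=\Capa(K)>0$, and put $u:=c^{-1/n}h_K$. If $\mu$ is a probability measure on $K$ with $E(\mu)<\infty$, then by (D) and (E),
$$
E(\mu)\ge\int(-u)\,d\mu-\frac{I(u)}{n+1}=\frac n{n+1}\,c^{-1/n}.
$$
Equality holds exactly when $u=u_\mu$, that is, when $\mu=\mu_K$. So $\mu_K$ is the only minimizer of $E$ among probability measures on $K$.

Part (2) of Theorem \ref{thmlim}, applied to $\mu_K$, gives the upper bound for $\inf_{K^N}W$. Part (1) gives the lower bound, and shows that $\mu_K$ is the only limit point of $L_{a^N}$. Part (3) gives $g_{a^N}\to u$.

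If $\Capa(K)=0$, then $K$ is pluripolar and every probability measure on $K$ has infinite energy. By part (1) the limit is $+\infty$. \qed

\subsection{Proof of Theorem \ref{thmgreedy}}

The set $K$ is infinite, so the $a_j$ are distinct. The inequality $G_{S_N}\le M_Nh_K$ follows from the definition of $h_K$. Put $\lambda:=(N/c)^{1/n}$ and $M_0=\Delta_0=0$. By \eqref{cheb} we have $\Delta_j\ge0$, and by construction
\begin{equation}
\label{greedysum}
H(a_1,\dots,a_N)=\sum_{j<N}M_j\le\frac n{n+1}N\lambda-\sum_{j<N}\Delta_j .
\end{equation}
Here $\frac n{n+1}N\lambda=N^{1+1/n}E(\mu_K)$. As in the previous proof, Theorem \ref{thmlim} for $H$ shows that $L_{S_N}\to\mu_K$, that $g_{S_N}\to c^{-1/n}h_K$, and that $\sum_{j<N}\Delta_j=o(N\lambda)$.

The sequence $M_j$ is nondecreasing, and $(j/N)^{1/n}\ge j/N$ for $j\le N$. Hence $\Delta_j\ge\Delta_N-\lambda(N-j)/N$. Since $\Delta_N\le\lambda$, summing the positive parts gives
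\begin{equation}
\label{pointwise}
\Delta_N^2\le\frac{2\lambda}N\sum_{j\le N}\Delta_j .
\end{equation}
So $\Delta_N=o(\lambda)$, which completes the proof of (1).

Under the hypothesis of (2), $h_K\in\T$. Apply Proposition \ref{key} with
$$
u=\lambda h_K,\qquad r=\dist(K,\partial\Om)\,N^{-1/(n\tau)}.
$$
Then $I(u)=N\lambda$ and $\sup_{B(a_j,r)}u\le-\lambda+O(1)$, so
$$
H(a_1,\dots,a_N)\ge\frac n{n+1}N\lambda-\frac{N\log N}{(n+1)\tau}-O(N).
$$
The two estimates now follow from \eqref{greedysum} and \eqref{pointwise}. \qed

\section{Random poles}
\label{secrandom}

After a translation and a dilation we may assume that $\Om\subset B(0,1/2)$. We write $\tilde G_S$, $\tilde H$, $\tilde W$ for the objects associated with the unit ball $\B$. On $\Om$ we have $\tilde G_S\le G_S$, so $W\le\tilde W$. We put $Y_N:=N^{-1-1/n}W$, a function on $\Om^N$.

\subsection{Exponential integrability}

\begin{lemma}
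\label{mt}
Let $0<\gamma<2(n+1)$ and $\Lambda>0$. There are $C$ and $N_0$ with the following property. Let $N\ge N_0$ and $0<\alpha\le\Lambda N^{-1/n}$, and let $a$ be any enumeration of a set $S\subset\Om$ of at most $N$ points. Then
$$
\int e^{-\alpha\tilde G_S}d\nu\le C\exp\Big(\frac{\alpha^{n+1}}{n\gamma^n}\,\tilde H(a)\Big).
$$
In particular, the same bound holds with $\tilde W(S)$ in place of $\tilde H(a)$.
\end{lemma}

\begin{proof}
In this proof, energies and capacities are relative to $\B$. Write $G:=\tilde G_S$, and for $0<\delta\le1/100$ put
$$
w_\delta(z):=\max_{|\zeta|\le\delta}G\big((1-\delta)z+\zeta\big),\qquad z\in\overline\B .
$$
This function is continuous and plurisubharmonic, and $G\le w_\delta\le0$ (take $\zeta=\delta z$). So it belongs to the class $\T$ of $\B$.

\smallskip
{\it Step 1: the energy of $w_\delta$.} For $p\in S$ we have $|p|\le1/2$, and an inclusion of balls gives $\sup_{B(p,\delta/3)}w_{\delta/3}\le w_\delta(p)$. By \eqref{mono} and Proposition \ref{key},
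$$
I(w_\delta)\le-\sum_{p\in S}w_\delta(p)\le\tilde H(a)+N\log\frac6\delta+\frac{I(w_{\delta/3})}{n+1}.
$$
The first inequality and (A) also show that $I(w_\delta)=O(\log(1/\delta))$ as $\delta\to0$ with $S$ fixed. We may therefore iterate indefinitely, and obtain
$$
I(w_\delta)\le\frac{n+1}n\,X,\qquad X:=\tilde H(a)+N\log\frac{18}\delta .
$$

\smallskip
{\it Step 2: the sublevel sets of $w_\delta$.} Choose $\gamma'\in(\gamma,2(n+1))$ and $\eta\in(0,1)$ with $(1+\eta)^{n+1}\gamma^n\le\gamma'^n$. Put $b:=n\gamma'/(n+1)<2n$.

For $t>0$ let $K:=\{w_\delta\le-t\}$. Then $w_\delta\le th_K$, so $t^{n+1}\Capa(K)\le I(w_\delta)$. By (F) and Young's inequality,
\begin{align*}
\nu(K)&\le C\exp\Big(-b\,t^{1+1/n}\big(\tfrac{n+1}nX\big)^{-1/n}\Big)\\
&\le C\exp\Big(-(1+\eta)\alpha t+\frac{(1+\eta)^{n+1}\alpha^{n+1}}{n\gamma'^n}X\Big).
\end{align*}

\smallskip
{\it Step 3: comparison of $w_\delta$ with $G$.} Let $\rho:=\sqrt\delta$, and let $G_\rho(z)$ be the mean of $G$ over $B(z,\rho)$. For $|z|\le1/2$, the mean value inequality and the negativity of $G$ give
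$$
w_\delta(z)\le\max_{\overline B(z,2\delta)}G\le(1+2\rho)^{-2n}G_\rho(z)\le(1-4n\rho)\,G_\rho(z).
$$
By Jensen's formula,
$$
\int_{B(0,1/2)}(G_\rho-G)\le C\rho^2\int_{B(0,3/4)}\Delta G\le C\rho^2\|G\|_{L^1(\B)} .
$$
Also $\|G\|_{L^1(\B)}\le CN$ by (A). Hence $\int(w_\delta-G)\,d\nu\le CN\sqrt\delta$. With Step 2 and Markov's inequality,
$$
\nu(\{G\le-t-1\})\le C\exp\Big(-(1+\eta)\alpha t+\frac{\alpha^{n+1}}{n\gamma^n}X\Big)+CN\sqrt\delta .
$$

\smallskip
{\it Step 4: the choice of $\delta$.} Take $\delta=(10N)^{-2}e^{-4\alpha t}$, so that
$$
X=\tilde H(a)+N\log(1800N^2)+4N\alpha t .
$$
Since $\alpha^{n+1}N\le\Lambda^{n+1}N^{-1/n}$, for $N\ge N_0$ we get
$$
\nu(\{G\le-t-1\})\le C\exp\Big(-\big(1+\tfrac\eta2\big)\alpha t+\frac{\alpha^{n+1}}{n\gamma^n}\tilde H(a)\Big).
$$
Multiply by $\alpha e^{\alpha(t+1)}$ and integrate over $t>0$.
\end{proof}

\begin{prop}
\label{partition}
If $0<\gamma_0<2(n+1)$, there is $C$ such that for all large $N$,
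$$
\int e^{\gamma_0N^{-1/n}\tilde W}d\nu^N\le C^N .
$$
\end{prop}

\begin{proof}
By the convexity of the exponential, it is enough to prove this for $\tilde H$. Choose $\gamma\in(\gamma_0,2(n+1))$ and define $\Lambda$ by $\Lambda^{-n}=\gamma_0^{-n}-\gamma^{-n}$.

Let $z_j(\alpha):=\int_{\Om^j}e^{\alpha\tilde H}d\nu^j$. Integrating in the last variable, Lemma \ref{mt} gives
$$
z_{j+1}(\alpha)\le C\,z_j\Big(\alpha+\frac{\alpha^{n+1}}{n\gamma^n}\Big),\qquad j<N,\quad\alpha\le\Lambda N^{-1/n}.
$$
Start from $\alpha_N:=\gamma_0N^{-1/n}$ and put $\alpha_j:=\alpha_{j+1}+\alpha_{j+1}^{n+1}/(n\gamma^n)$. The inequality $(1+x/n)^{-n}\ge1-x$ gives $\alpha_j^{-n}\ge\alpha_{j+1}^{-n}-\gamma^{-n}$. Hence $\alpha_j\le\Lambda N^{-1/n}$ for all $j\ge1$, and the recursion applies at every step. Since $z_1=1$, we get $z_N(\alpha_N)\le C^{N-1}$.
\end{proof}

\subsection{Concentration of the energy}

We use Sanov's theorem \cite{DZ} in its local form. For every probability measure $\mu$ on $\overline\Om$, the upper and lower limits of $N^{-1}\log\nu^N(\{L_a\in U\})$ both tend to $-\Ent(\mu)$ as the neighborhood $U$ shrinks to $\mu$.

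\begin{prop}
\label{conc}
If $\Ent(\mu)<\infty$, then $E(\mu)<\infty$. Moreover, for all $\eta,A>0$ there is a neighborhood $U$ of $\mu$ such that for large $N$,
$$
\nu^N\big(\{L_a\in U,\ |Y_N-E(\mu)|>\eta\}\big)\le e^{-AN}.
$$
\end{prop}

\begin{proof}
Let $y<E(\mu)$. By \eqref{affine}, there is a neighborhood $U$ such that $Y_N>y$ on $\{L_a\in U\}$ for large $N$. This settles the lower deviations. Combined with Sanov's theorem and Proposition \ref{partition} for $\gamma_0=1$, it also gives $y-\Ent(\mu)\le\log C$. So $E(\mu)<\infty$.

Suppose that the bound for upper deviations fails for some $\eta$ and $A$. By Proposition \ref{partition} there is $R$ such that $\nu^N(\{\tilde W>RN^{1+1/n}\})\le e^{-(A+1)N}$ for large $N$. Then, along a sequence of integers $N$, there are neighborhoods $U_N$ shrinking to $\mu$ such that the symmetric sets
$$
D_N:=\{L_a\in U_N,\ Y_N>E(\mu)+\eta,\ \tilde W\le RN^{1+1/n}\}
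$$
satisfy $\nu^N(D_N)\ge e^{-(A+1)N}$. In the rest of the proof, $\EE$ denotes expectation for $\nu^N$ conditioned on $D_N$.

\smallskip
{\it Step 1: discarding the first points.} Fix $\eps\in(0,1)$ and $\alpha>0$. By symmetry,
$$
\EE\,W=\sum_{j<N}\EE[-G_{S_j}(a_{j+1})]=\sum_{j<N}\EE[-G_{S_j}(a_N)].
$$
The terms increase with $j$. Hence
\begin{equation}
\label{contra}
(1-\eps)(E(\mu)+\eta)\le\limsup_N\frac1N\sum_{\eps N\le j<N}\Big(\frac jN\Big)^{1/n}\EE[-g_{S_j}(a_{j+1})].
\end{equation}

\smallskip
{\it Step 2: smoothing.} On $D_N$ we have $\tilde W(S_j)\le RN^{1+1/n}$ for all $j$, by (A). Apply Lemma \ref{mt} with $\Lambda=2\alpha\eps^{-1/n}$. It gives $C_1$ such that on $D_N$, for large $N$ and $j\ge\eps N$, the function $g_{S_j}$ belongs to
$$
\G_1:=\Big\{g\in\G:\int e^{-2\alpha g}d\nu\le C_1\Big\}.
$$
This set is compact in $L^1(\Om)$, by Fatou's lemma.

Extend its elements by $0$ outside $\Om$, and let $\chi$ be a smooth mollifier. As the support of $\chi$ shrinks, $g*\chi\to g$ in $L^1$ uniformly for $g\in\G_1$. The functions $e^{\alpha|g-g*\chi|}\le e^{-\alpha g}+e^{-\alpha g}*\chi$ stay bounded in $L^2(\nu)$. So we can fix $\chi$ such that
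\begin{equation}
\label{smooth}
\int e^{\alpha|g-g*\chi|}d\nu\le2,\qquad g\in\G_1 .
\end{equation}

Let $\xi_j:=|g_{S_j}-g_{S_j}*\chi|(a_{j+1})$ if $g_{S_j}\in\G_1$, and $\xi_j:=0$ otherwise. Integrating successively in $a_N,a_{N-1},\dots$, we get $\int e^{\alpha\sum\xi_j}d\nu^N\le2^N$. By Jensen's inequality and the lower bound for $\nu^N(D_N)$,
\begin{equation}
\label{xi}
\frac1N\sum_j\EE\,\xi_j\le\frac{A+1+\log2}\alpha .
\end{equation}

\smallskip
{\it Step 3: the smoothed terms.} By symmetry,
$$
b_j:=\EE[-g_{S_j}*\chi(a_{j+1})]=\EE\int(-g_{S_j}*\chi)\,dL_{S_N\setminus S_j}.
$$
The integrands are uniformly bounded. Let $j=\lfloor sN\rfloor$ with $\eps<s<1$. Given $S_N$, the set $S_j$ is a uniformly random subset with $j$ elements. So $L_{S_j}$ and $L_{S_N\setminus S_j}$ both tend to $\mu$ in probability.

Consider any deterministic sequence of tuples in $D_N$ along which these two measures tend to $\mu$ and $g_{S_j}\to u\in\G_1$. Then $g_{S_j}*\chi\to u*\chi$ uniformly, so the integral tends to
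\begin{align*}
\int(-u*\chi)\,d\mu&\le\int(-u)\,d\mu+\int|u-u*\chi|\,d\mu\\
&\le\frac{n+1}nE(\mu)+\frac{\Ent(\mu)+\log2}\alpha .
\end{align*}
Here we used Lemma \ref{limit}, \eqref{smooth}, and the inequality $\int f\,d\mu\le\Ent(\mu)+\log\int e^fd\nu$. Since $\G_1$ is compact, the last line is also an upper bound for $\limsup_Nb_{\lfloor sN\rfloor}$.

Insert this bound and \eqref{xi} into \eqref{contra}, using Fatou's lemma in $s$ and $\int_0^1s^{1/n}ds=n/(n+1)$. We find
$$
(1-\eps)(E(\mu)+\eta)\le E(\mu)+\frac{\Ent(\mu)+A+1+2\log2}\alpha .
$$
This is false for small $\eps$ and large $\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{thmgibbs}}

By Proposition \ref{partition} and H\"older's inequality, there are $q>1$ and $C$ such that for large $N$ and all Borel sets $D\subset\Om^N$,
\begin{equation}
\label{holder}
\int_De^{-\beta NY_N}d\nu^N\le e^{CN}\nu^N(D)^{1/q}.
\end{equation}
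In particular $Z_{N,\beta}<\infty$.

\begin{proof}[Proof of part (1)]
Let $\Gamma_N$ be the image of $e^{-\beta NY_N}\nu^N$ under $a\mapsto L_a$. We claim that the upper and lower limits of $N^{-1}\log\Gamma_N(U)$ both tend to $-F_\beta(\mu)$ as $U$ shrinks to $\mu$.

If $\Ent(\mu)=\infty$, this follows from Sanov's theorem and \eqref{holder}. Otherwise, apply Proposition \ref{conc} with $A$ large. By \eqref{holder}, the part of $\{L_a\in U\}$ where $|Y_N-E(\mu)|>\eta$ is negligible both for $\nu^N$ and for the weighted measure. On the rest, the weight differs from $e^{-\beta NE(\mu)}$ by a factor of at most $e^{|\beta|\eta N}$. As $\eta$ is arbitrary, Sanov's theorem gives the claim.

The claim implies that $F_\beta$ is lower semicontinuous. The space of probability measures on $\overline\Om$ is compact, so the usual covering argument \cite[Theorem 4.1.11]{DZ} gives the large deviation bounds for $\Gamma_N$ with the function $F_\beta$. Applied to the whole space, they give the limit of $N^{-1}\log Z_{N,\beta}$. Dividing by $Z_{N,\beta}$ completes the proof.
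\end{proof}

\begin{proof}[Proof of part (2)]
Let $\mu$ be a minimizer and $u=u_\mu$. For $\sigma$ of finite entropy, put $J(\sigma):=\Ent(\sigma)-\beta\int u\,d\sigma$. By the Gibbs variational principle, $\inf J=-\log\int e^{\beta u}d\nu$, and the infimum can be attained only by the right hand side of \eqref{mfe}. So we must show that $\mu$ minimizes $J$.

If $\beta\le0$, then (D) gives $F_\beta(\sigma)\le J(\sigma)-\beta I(u)/(n+1)$, with equality for $\sigma=\mu$. The conclusion follows.

If $\beta>0$, let $\sigma$ be the right hand side of \eqref{mfe}, which has bounded density. Put $\mu_\eps:=(\mu+\eps\sigma)/(1+\eps)$. By parts (2) and (3) of Theorem \ref{thmlim}, inequality \eqref{perturb} holds with $u=u_\mu$. By the homogeneity of $E$,
$$
E(\mu_\eps)\le E(\mu)+\eps\int(-u)\,d(\sigma-\mu)+o(\eps).
$$
The convexity of the entropy then gives
$$
0\le F_\beta(\mu_\eps)-F_\beta(\mu)\le\eps\big(J(\sigma)-J(\mu)\big)+o(\eps).
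$$
So $J(\mu)\le J(\sigma)=\inf J$.

For $\beta\ge0$, uniqueness follows from the strict convexity of $F_\beta$.
\end{proof}

\begin{proof}[Proof of part (3)]
Let $\mu$ be a minimizer. By parts (1) and (3) of Theorem \ref{thmlim}, there are an open neighborhood $U_\mu$ and $\eta>0$ such that for large $N$,
$$
L_a\in U_\mu\ \text{ and }\ Y_N\le E(\mu)+\eta\quad\Longrightarrow\quad\|g_a-u_\mu\|_{L^1}<\eps .
$$
By Proposition \ref{conc} and \eqref{holder}, we can shrink $U_\mu$ so that the event $\{L_a\in U_\mu,\ Y_N>E(\mu)+\eta\}$ has exponentially small $P_{N,\beta}$-probability.

Finitely many of the $U_\mu$ cover the compact set of minimizers. By part (1), the probability that $L_a$ lies in none of them is exponentially small as well.
\end{proof}

\section{Examples: product sets and colliding poles}
\label{ex}

\subsection{Product sets}

\begin{proof}[Proof of Proposition \ref{examples} (i)]
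Fix $0<r<1$, and let $A_p:=\{\zeta\in\D:\zeta^p=r^p\}$ and $S:=A_p\times A_q\subset\D^2$. By the product property \cite{Ed},
$$
G_S(z)=\max\Big(\log\Big|\frac{z_1^p-r^p}{1-r^pz_1^p}\Big|,\ \log\Big|\frac{z_2^q-r^q}{1-r^qz_2^q}\Big|\Big).
$$
Let $p,q\to\infty$ with $q/p\to t^2$, where $t\ge1$. For every $t$, $L_S$ tends to the Haar measure $\mu$ of the torus $|z_1|=|z_2|=r$, while
$$
g_S\to\max\big(t^{-1}\log|z_1|,\ t\log|z_2|,\ t^{-1}\log r\big)\quad\text{in }L^1 .
$$
These limits are distinct. The one with $t=1$ is $u_\mu$, which is bounded, so $E(\mu)<\infty$.
\end{proof}

For $t>1$, the Monge-Amp\`ere measure of the limit lies on the torus $|z_1|=r$, $|z_2|=r^{1/t^2}$, at a positive distance from all the poles.

\subsection{Colliding poles}

\begin{proof}[Proof of Proposition \ref{examples} (ii)]
Fix a ball $B(p,R)\subset\Om$. Let $\eps<R/2$ and $T:=\log(R/(2\eps))$. The function $u:=N^{1/n}\max(G_{\{p\}},-T)$ equals $-N^{1/n}T$ on $B(p,2\eps)$, and $I(u)=N^{1+1/n}T$.

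For $a\in B(p,\eps)^N$, Proposition \ref{key} with $r=\eps$ gives
$$
W(a)\ge\frac n{n+1}\big(N^{1+1/n}-N\big)\log\frac1\eps-C_N,
$$
with $C_N$ independent of $\eps$. So for $\beta<0$ there is $c_N>0$ such that
$$
Z_{N,\beta}\ge c_N\,\eps^{\,nN\left(2-\frac{|\beta|}{n+1}(1-N^{-1/n})\right)} .
$$
If $|\beta|>2(n+1)$, the exponent is negative for large $N$. Letting $\eps\to0$ gives $Z_{N,\beta}=\infty$.
\end{proof}

\end{document}
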